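\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{para}[thm]{\bf}
\newtheorem{exa}[thm]{\bf Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gm}{\widehat{\mathbb G}_m}
\newcommand{\kp}{\mathfrak p}
\newcommand{\kP}{\mathfrak P}
\newcommand{\km}{\mathfrak m}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{On integral weights in $p$-adic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
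We prove an Ax--Lindemann theorem for closed formal subschemes of a $p$-divisible formal group and deduce a Mordell--Lang theorem for them: in a finitely generated group, the points of height at most $H$ on such a subscheme are covered by $O(H^\epsilon)$ cosets which lie on it entirely. As applications, we describe the set of weights in which $\GL_d$ over a number field has ordinary cohomology of a given tame level, and the algebraic relations between the Hodge--Tate--Sen weights of a triangular family of Galois representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a finite extension $E/\Q_p$ with ring of integers $\cO$. Hida families, their Selmer groups and their $p$-adic $L$-functions live over an Iwasawa algebra $\Lambda=\cO[[T_1,\dots,T_n]]$. Classical objects are recovered at the integral weights $T_i=q^{k_i}-1$, where $q$ is a fixed principal unit and $k\in\Z^n$, and at their twists by characters of finite order. This leads to a basic question: which integral weights can lie on the zero locus $V$ of an ideal of $\Lambda$? It is especially relevant for groups without discrete series, whose ordinary cuspidal families are expected to contain few classical points \cite{APS08,CM09}.

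For $n=1$ the Weierstrass preparation theorem gives the answer. If $V$ is defined by polynomials, the weights form a finite union of cosets by Laurent's theorem \cite{La84}, the Mordell--Lang conjecture for tori. For general $V$, the characters of finite order on $V$ were described by Monsky \cite{Mo81} and Serban \cite{Se18}. However, Serban \cite{Se23} showed that the literal analogue of Mordell--Lang fails for power series. I do not know of any earlier description of the integral weights on a general $V$. We give one here, for every $p$-divisible formal group.

For $\Sigma\subset\Z^m$ put $\Sigma(H)=\Sigma\cap[-H,H]^m$. We call $\Sigma$ \emph{almost linear} if there is a finite set $\mathcal D$ of subgroups of $\Z^m$ with the following property. For each $\epsilon>0$ there is a constant $C_\epsilon$ such that, for all $H\geq1$,
\begin{itemize}
\item $\Sigma(H)$ is covered by at most $C_\epsilon H^\epsilon$ cosets of members of $\mathcal D$, and
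\item each of these cosets is contained in $\Sigma$.
\end{itemize}
Let $\cG$ be a commutative formal group over $\cO$ of dimension $n$ and finite height, with coordinate ring $\Lambda$. Weight space is the case $\cG=\Gm^n$.

\begin{thm}\label{ML}
Let $V\subset\cG(\overline\Z_p)$ be the zero locus of an ideal of $\Lambda$, and let $\gamma:\Z^m\to\cG(\overline\Z_p)$ be a homomorphism.
\begin{enumerate}
\item The set $\gamma^{-1}(V)$ is almost linear.
\item If $\cG=\Gm^n$, the set of $a\in\Z^m$ such that $\gamma(a)\zeta\in V$ for some torsion point $\zeta$ is also almost linear.
\end{enumerate}
\end{thm}

Let $\Sigma$ be one of these sets, assumed non-empty, and let $\mu$ be the largest rank of a coset contained in it. Then
\[H^\mu\ll\#\Sigma(H)\ll_\epsilon H^{\mu+\epsilon}\qquad(H\to\infty).\]
Thus the exponent of growth is always an integer. For example, a bounded $p$-adic $L$-function in any number of variables either vanishes on a whole arithmetic progression of weights, or vanishes at only $O(H^\epsilon)$ weights of size at most $H$. The number of cosets cannot be bounded independently of $H$: in Example \ref{example} one needs $\gg\log H$ of them.

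Our first application concerns $\GL_d$ over an arbitrary number field. Fix a neat tame level and a maximal ideal $\km$ of the spherical Hecke algebra. Let $X_c$ be the locally symmetric space of level $\Gamma_1(p^c)$ and $\mathcal V_\nu$ the $E$-local system of highest weight $\nu$; see \ref{hida}.

\begin{thm}\label{coh}
For each $i$, the dominant weights $\nu$ such that $H^i(X_c,\mathcal V_\nu)^{\mathrm{ord}}_\km\neq0$ for some $c$ are exactly the dominant elements of an almost linear subset of the weight lattice.
\end{thm}

Theorem \ref{ML} is proved by the strategy of Pila and Zannier \cite{PZ08}. The $p$-adic counting theorem of Cluckers--Comte--Loeser \cite{CCL15} controls the integral points of an analytic set away from the algebraic varieties inside it. Our task is to show that these varieties are linear. Write $\Lambda_E=\Lambda[1/p]$, and let $\exp$ be the exponential of $\cG$.

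\begin{thm}[Ax--Lindemann]\label{AL}
Let $z=(z_1,\dots,z_n)$ be power series in $E[[u_1,\dots,u_k]]$ which have no constant term and are algebraic over $E(u_1,\dots,u_k)$. If $f\in\Lambda_E$ and $f(\exp z)=0$, then $f\circ\exp$ vanishes on the subspace of $E^n$ spanned by the coefficients of $z$.
\end{thm}

The boundedness of $f$ is essential, as the function $\log(1+T_2)-\log(1+T_1)^2$ shows. So is the finiteness of the height, as $T_2-T_1^2$ shows for the additive group.

The proof of Theorem \ref{AL} uses two properties of the logarithm of $\cG$.
\begin{enumerate}
\item It satisfies a first-order differential equation with coefficients in $\Lambda$. Hence the argument with differential forms of Ax \cite{Ax71} can be run over quotients of $\Lambda$. In Ax's setting it produces linear forms in the logarithms which are constant. Here they are only \emph{bounded} on $V$, and they need not be constant.
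\item Multiplication by $p^j$ is a finite map which makes any bounded linear form in the logarithms small. This gives an upper bound for $\dim V$ (Lemma \ref{dimension}) that is exactly strong enough to finish the argument.
\end{enumerate}
The same method shows that algebraic relations between Sen weights in a triangular family are linear up to bounded functions (Theorem \ref{sen}).

\begin{rem}
We do not prove that the linear families in Theorem \ref{coh} come from functoriality, so the conjectures of \cite{APS08,CM09} are not settled here. Our method says nothing about families which are not triangular at $p$. I also do not know whether $H^\epsilon$ can be replaced by a power of $\log H$.
\end{rem}

In \S\ref{logs} we study logarithms on formal subschemes and prove Theorem \ref{AL}. Theorem \ref{ML} is proved in \S\ref{points}, and the applications are in \S\ref{app}.

\subsection*{Notation}
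The group law of $\cG$ is written $\oplus$, or multiplicatively when $\cG=\Gm^n$. Translation by a point of $\cG(\cO)$ is an automorphism of $\Lambda$. The rigid generic fibre of $\cG$ is the open unit polydisc $\D$, and $[p]:\D\to\D$ is finite.

Let $\lambda=(\lambda_1,\dots,\lambda_n)$ be the logarithm, with $\lambda\equiv T$ modulo degree $2$. It is an \'etale homomorphism $\D\to\mathbb A^n$ and restricts to an automorphism of the closed polydisc $\B$ of radius $|p|^2$. The forms $\omega_i=d\lambda_i$ are a basis of $\bigoplus_j\Lambda\,dT_j$. We define derivations $D_i$ of $\Lambda$ by $df=\sum_iD_if\cdot\omega_i$. For $c,v\in E^n$ put
\[\lambda_c=\sum c_i\lambda_i,\qquad\omega_c=\sum c_i\omega_i,\qquad D_v=\sum v_iD_i.\]
Then $(D_vf)\circ\exp$ is the derivative of $f\circ\exp$ in the direction $v$.

\section{Logarithms on formal subschemes}\label{logs}

\subsection{Bounded logarithms}

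\begin{para}\label{setup}
Let $\kp$ be a prime ideal of $\Lambda_E$. Put $R=\Lambda_E/\kp$ and $F=\Frac R$, and let $V\subset\D$ be the rigid space defined by $\kp$. We use the following facts (\cite[7.1.9]{dJ95}, \cite[\S2]{Co99}).
\begin{itemize}
\item The points of $V$ are the maximal ideals of $R$, and the completed local rings agree.
\item $V$ is reduced and irreducible, of pure dimension $\dim R$. In particular, a function on $V$ which vanishes in one completed local ring is zero.
\end{itemize}
All elements of $R$ are bounded functions on $V$. Let $\Omega_F$ be the quotient of $\bigoplus_iF\,dT_i$ by the span of the $df$ with $f\in\kp$. It receives a derivation $d:F\to\Omega_F$.
\end{para}

\begin{lem}\label{omega}
$\dim_F\Omega_F\leq\dim V$.
\end{lem}

\begin{proof}
The complete local domain $\Lambda/(\kp\cap\Lambda)$ is finite over a subring $\cO[[S_1,\dots,S_r]]$ with $r=\dim V$. Each $T_i$ is a simple root of its minimal polynomial over this subring. Differentiating that equation shows that $dT_i$ lies in the span of $dS_1,\dots,dS_r$.
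\end{proof}

\begin{lem}\label{bounded}
Let $c\in E^n$, and suppose that $\omega_c=dg$ in $\Omega_F$ for some $g\in F$. Then $\lambda_c|_V$ is bounded and algebraic over $F$.
\end{lem}

\begin{proof}
Write $g=a/b$ with $a,b\in R$. The identity $\omega_c=dg$ holds on $V$ away from the zeros of some non-zero multiple of $b$ in $R$. Choose a smooth point $x$ outside these zeros. In the completed local ring at $x$, the function $\lambda_c-g$ has differential zero. It is therefore a root of a monic polynomial $Q\in E[X]$, say of degree $e$. By \ref{setup}, the function $b^eQ(\lambda_c-a/b)$ vanishes on all of $V$. Hence $\lambda_c$ is algebraic over $F$, and $\lambda_c-g$ is bounded on the locus $b\neq0$.

Expanding the same equation shows that $a^e$ belongs to the ideal $(a^{e-1}b,a^{e-2}b^2,\dots,b^e)$ in every completed local ring of $R$. By faithful flatness it belongs to this ideal in $R$. So $g$ is integral over $R$, hence bounded on the locus $b\neq0$. This locus is dense, and therefore $\lambda_c$ is bounded on $V$.
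\end{proof}

The next lemma is where the finiteness of the height is used.

\begin{lem}\label{dimension}
Let $N\subset E^n$ be a subspace such that $\lambda_c$ is bounded on $V$ for each $c\in N$. Then $\dim V\leq n-\dim N$.
\end{lem}

\begin{proof}
After a change of coordinates in $\GL_n(\cO)$, we may assume that $N$ is spanned by the first $s$ basis vectors. Put $V_j=V\cap[p^j]^{-1}(\B)$. Since $[p^j]$ is finite, $V_j$ is an affinoid open subset of $V$. For large $j$ it is non-empty, hence of dimension $\dim V$. The map
\[p^{j-2}\lambda=p^{-2}\lambda\circ[p^j]\]
from $V_j$ to the closed unit polydisc is finite. For large $j$, its first $s$ coordinates have supremum norm less than $1$.

Passing to canonical reductions preserves finiteness and dimension \cite[\S6.3]{BGR84}. We obtain a finite map from the reduction of $V_j$ to affine $n$-space over the residue field, whose first $s$ coordinates vanish. Thus $\dim V\leq n-s$.
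\end{proof}

\subsection{The differential equation}

\begin{para}\label{germ}
Let $z=(z_1,\dots,z_n)$ be any elements of $E[[u]]=E[[u_1,\dots,u_k]]$ without constant term, and let $\rho$ be the rank of the matrix $(\partial z_i/\partial u_j)$. Put $A=\Lambda_E[y_1,\dots,y_n]$ and consider
\[\varphi:A\to E[[u]],\qquad T\mapsto\exp z,\quad y\mapsto z.\]
Let $\kP=\ker\varphi$ and $\kp=\kP\cap\Lambda_E$, and define $F$ and $V$ from $\kp$ as in \ref{setup}. The field $M=\Frac(A/\kP)$ is the subfield $F(z)$ of $\mathbb K=\Frac E[[u]]$.

Let $\Omega_A$ be the free $A$-module on the $dT_i$ and $dy_i$, and let $\Omega_M$ be the quotient of $\Omega_A\otimes_AM$ by the span of $d\kP$. The ideal of $\bigwedge^\bullet\Omega_A$ generated by $\kP$ and $d\kP$ is stable under $d$, so $d$ descends to $\bigwedge^\bullet\Omega_M$. By the chain rule there is a pull-back map
\[\varphi^*:\Omega_M\otimes_M\mathbb K\to\bigoplus_j\mathbb K\,du_j.\]
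It has rank $\rho$, and it kills the closed forms $\eta_i=dy_i-\omega_i$. Put
\[N=\Big\{c\in E^n:\sum c_i\eta_i=0\text{ in }\Omega_M\Big\}.\]
\end{para}

\begin{prop}\label{AS}
With this notation:
\begin{enumerate}
\item $\dim_M\Omega_M\geq n-\dim N+\rho$;
\item for $c\in N$, the function $\lambda_c$ is bounded on $V$ and algebraic over $F$;
\item $\dim V\leq n-\dim N$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) This step is Ax's argument. Choose a basis $\{\eta_i\}_{i\in J}$ of the $M$-span of the $\eta_i$, and write $\eta_l=\sum_{i\in J}c_i\eta_i$ with $c_i\in M$. Applying $d$ gives $\sum_{i\in J}dc_i\wedge\eta_i=0$. Wedging with all but one of the basis elements shows that each $dc_i$ lies in the span of the $\eta_j$. Hence $\varphi^*dc_i=0$, which means that $c_i\in E$. So all relations between the $\eta_i$ are defined over $E$, and their span has dimension $n-\dim N$. This span lies in the kernel of a map of rank $\rho$.

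(2) Let $c\in N$. There is $b\in A\setminus\kP$ such that
\begin{equation}\label{relation}
b\Big(\sum c_i\,dy_i-\omega_c\Big)\in A\,d\kP+\kP\,\Omega_A.
\end{equation}
By the Nullstellensatz, there are a finite extension $F'/F$ and an $F$-algebra map $F[z]\to F'$ which does not kill $\varphi(b)$. Let $\psi:A\to F'$ be the composite with $\varphi$. The derivation $d$ of $F$ extends uniquely to $d:F'\to\Omega_F\otimes_FF'$.

Consider the $\psi$-linear map $\Omega_A\to\Omega_F\otimes_FF'$ given by $dT_i\mapsto dT_i$ and $dy_i\mapsto d\psi(y_i)$. It sends $df$ to $d\psi(f)$ for every $f\in A$, so it kills the right side of \eqref{relation}. Therefore $\omega_c=d\psi(\sum c_iy_i)$. The trace from $F'$ to $F$ commutes with $d$, so $\omega_c$ is already exact in $\Omega_F$. Now apply Lemma \ref{bounded}.

(3) follows from (2) and Lemma \ref{dimension}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AL}]
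Since the $z_i$ are algebraic over $E(u)$, the Jacobian criterion gives $\trdeg_EE(z)=\rho$. Hence the span $\Omega'\subset\Omega_M$ of the $dy_i$ has dimension at most $\rho$. By Lemma \ref{omega} and Proposition \ref{AS}(3), we have $\dim\Omega_F\leq n-\dim N$. The map
\begin{equation}\label{split}
(\Omega_F\otimes_FM)\oplus\Omega'\to\Omega_M
\end{equation}
is surjective. By Proposition \ref{AS}(1), it must be an isomorphism, and both bounds are equalities.

For $c\in N$, the form $\omega_c=\sum c_i\,dy_i$ lies in both summands, so it is zero. This has two consequences. First, $\sum c_iz_i=0$, so the coefficients of $z$ lie in $N^\perp$. Second, $N\otimes_EF$ lies in the kernel of the surjection $F^n\to\Omega_F$ given by the $\omega_i$. By dimension it is the whole kernel.

This kernel contains $(D_1f,\dots,D_nf)$ for each $f\in\kp$. Hence $D_v\kp\subset\kp$ for every $v\in N^\perp$. Elements of $\kp$ vanish at the origin. So for $f\in\kp$, all derivatives of $f\circ\exp$ along $N^\perp$ vanish at the origin, and $f\circ\exp$ vanishes on $N^\perp$.
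\end{proof}

\subsection{Independence of logarithms}
We record two consequences which will be needed in \S\ref{points}.

\begin{cor}\label{linear}
Let $v_1,\dots,v_k\in E^n$ and $z=\sum u_jv_j$. Suppose that $g_0,\dots,g_k\in\Lambda_E$ satisfy
\[g_0(\exp z)+\sum_{j=1}^ku_j\,g_j(\exp z)=0.\]
Then $g_j(\exp z)=0$ for all $j$.
\end{cor}

\begin{proof}
After an $E$-linear change of the variables $u_j$, we may assume that $v_1,\dots,v_\rho$ are linearly independent and the other $v_j$ are zero. For $j>\rho$, differentiating in $u_j$ gives $g_j(\exp z)=0$. What remains is a relation in $M$, and $du_1,\dots,du_\rho$ is a basis of $\Omega'$. Apply $d$ and project to $\Omega'$ using \eqref{split}. This gives $g_j(\exp z)=0$ for $1\leq j\leq\rho$, and then for $j=0$.
\end{proof}

The second consequence is a form of the Kolchin--Ostrowski theorem \cite{Ko68}.

\begin{cor}\label{independent}
In the situation of \ref{setup}, suppose that $V$ has a smooth $E$-rational point. Then there is a subspace $N\subset E^n$ such that:
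\begin{enumerate}
\item for $c\in N$, the function $\lambda_c|_V$ is bounded and algebraic over $F$;
\item if $c_1,\dots,c_t\in E^n$ are linearly independent modulo $N$, the functions $\lambda_{c_j}|_V$ are algebraically independent over $F$.
\end{enumerate}
\end{cor}

\begin{proof}
Translation changes $\lambda$ by a constant, so we may assume that the smooth point is the origin. Identify the completed local ring of $V$ there with $E[[u]]$, and let $z$ be the image of $\lambda$. Then \ref{germ} recovers the given $\kp$, and $\rho=\dim V$. Part (1) is Proposition \ref{AS}(2). Moreover,
\[n-\dim N+\dim V\leq\dim\Omega_M\leq\dim\Omega_F+\trdeg_FM.\]
By Lemma \ref{omega} we get $\trdeg_FF(\lambda)\geq n-\dim N$. Together with (1), this proves (2).
\end{proof}

\section{Integral points}\label{points}

\subsection{Linear subspaces}

\begin{para}\label{X}
Let $I\subset\Lambda$ be an ideal and $v:\Z_p^m\to p^2\cO^n$ a $\Z_p$-linear map. For $f\in I$, the function $\Phi_f(a)=f(\exp v(a))$ belongs to the Tate algebra $E\langle a_1,\dots,a_m\rangle$. Put
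\[X=\{a\in\Z_p^m:\Phi_f(a)=0\text{ for all }f\in I\}.\]
A \emph{flat} of direction $U$ is a set $(a+U)\cap\Z_p^m$, where $a\in\Z_p^m$ and $U\subset\Q_p^m$ is a subspace. On a flat, $\Phi_f$ is given by a single convergent power series. So it vanishes on the flat as soon as its Taylor expansion along $U$ vanishes at one point.

The set $X$ is subanalytic in the sense of Denef and van den Dries \cite{DvdD88}. We recall that subanalytic sets are stable under Boolean operations and projections, and are finite unions of analytic submanifolds. Their dimension does not increase under projections and is definable in families. A countable subanalytic set is finite.
\end{para}

\begin{lem}\label{good}
Let $Z\subset\mathbb A^m_{\Q_p}$ be an irreducible closed subvariety with $\dim(X\cap Z(\Q_p))=\dim Z$. Then $Z(\Q_p)\cap\Z_p^m$ lies in a flat contained in $X$.
\end{lem}

\begin{proof}
The set $X$ contains a neighbourhood in $Z(\Q_p)$ of some smooth point $a_0$. Using suitable coordinate functions as local parameters $u$, we can parametrize $Z$ near $a_0$ as $a_0+a(u)$, where the entries of $a(u)$ are algebraic power series without constant term. Let $U$ be the span of the coefficients of $a(u)$. Since $Z$ is irreducible, $Z\subset a_0+U$.

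Apply Theorem \ref{AL} to $z=v(a(u))$ and to the translate of $f\in I$ by $\exp v(a_0)$. It shows that the Taylor expansion of $\Phi_f$ at $a_0$ vanishes along $U$.
\end{proof}

\begin{prop}\label{directions}
The maximal flats contained in $X$ have only finitely many directions.
\end{prop}

\begin{proof}
Every $k$-dimensional subspace of $\Q_p^m$ has a basis $w_1,\dots,w_k\in\Z_p^m$ whose matrix has the identity as one of its $k\times k$ submatrices. Fix $k$ and the position of this submatrix. The set $Y$ of all $(a,w_1,\dots,w_k)$ which define a maximal flat of $X$ in this way is subanalytic. We must show that $w=(w_1,\dots,w_k)$ takes finitely many values on $Y$.

Suppose not. Then it takes uncountably many values, so it is not locally constant on one of the manifolds making up $Y$. Hence there is an analytic arc $(a(t),w(t))$ in $Y$ with $w'(0)\neq0$. After rescaling $t$, its entries lie in $\Z_p[[t]]$ and it lies in $Y$ for all $t\in p\Z_p$.

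Let $J\subset\cO[[t,T]][1/p]$ be the ideal of functions vanishing at all the points
\begin{equation}\label{family}
\Big(t,\ \exp v\big(a(t)+\textstyle\sum_ju_jw_j(t)\big)\Big),\qquad t\in p\Z_p,\ u\in\Z_p^k.
\end{equation}
It contains $I$. Let $f\in J$. Differentiating in $u_j$ shows that $D_{v(w_j(t))}f\in J$. Differentiating in $t$ shows that
\[\big(\partial_tf+D_{v(a'(t))}f\big)+\sum_ju_j\,D_{v(w_j'(t))}f\]
vanishes at the points \eqref{family}. Fix $t$, translate by $\exp v(a(t))$, and apply Corollary \ref{linear}. Since $t$ is arbitrary, we find that $D_{v(w'_j(t))}f\in J$.

Thus $J$ is stable under both families of derivations. These commute with setting $t=0$. So for $f\in I$, the Taylor expansion of $\Phi_f$ at $a(0)$ vanishes along the span $U'$ of the $w_j(0)$ and the $w'_j(0)$. Hence $X$ contains the flat through $a(0)$ of direction $U'$.

Some $w_j'(0)$ is non-zero. Its entries in the $k$ distinguished positions are zero, so it is not in the span of $w_1(0),\dots,w_k(0)$. This contradicts maximality.
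\end{proof}

\subsection{Proof of the main result I: counting}
We use the following result, which comes from the parametrization theorem of \cite{CCL15} and the determinant method.

\begin{thm}[{\cite[\S4]{CCL15}}]\label{CCL}
Let $Y\subset\Z_p^l\times\Z_p^k$ be subanalytic, with all fibres $Y_b\subset\Z_p^k$ of dimension less than $k$. For each $\epsilon>0$ there are $\delta$ and $C$ such that, for all $b$ and all $H\geq1$, the set $Y_b\cap\Z^k\cap[-H,H]^k$ lies on at most $CH^\epsilon$ algebraic hypersurfaces of degree at most $\delta$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{ML}(1)]
Enlarge $E$ so that $\gamma$ takes values in $\cG(\cO)$, and choose $j$ with $\gamma(p^j\Z^m)\subset\B$. For $b,a\in\Z^m$ we have
\[\gamma(b+p^ja)=\gamma(b)\oplus\exp v(a),\qquad v(a)=\lambda(\gamma(p^ja)).\]
A finite union of almost linear sets is almost linear. Treating each class $b$ modulo $p^j$ separately and translating the ideal by $\gamma(b)$, we are reduced to showing that $X\cap\Z^m$ is almost linear, for $X$ as in \ref{X}.

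The integral points of a flat of direction $U$, if there are any, form a coset of $U\cap\Z^m$. By Proposition \ref{directions}, it is enough to cover $\Sigma(H)=X\cap\Z^m\cap[-H,H]^m$ by $O(H^\epsilon)$ flats contained in $X$, since each can be enlarged to a maximal one.

We follow the induction of Pila and Wilkie \cite{PW06}. Call an irreducible subvariety of $\mathbb A^m_{\Q_p}$ \emph{good} if it satisfies the hypothesis of Lemma \ref{good}. Let $Z$ be irreducible of dimension $k$ and degree at most $\Delta$, and suppose it is not good. If $k=0$, then $Z$ does not meet $X$.

If $k>0$, choose $k$ coordinates which are algebraically independent on $Z$, and let $\pi$ be the corresponding projection. Then $\pi(X\cap Z(\Q_p))$ has dimension less than $k$. The variety $Z$ is cut out by polynomials of degree at most $\Delta$, so these images belong to finitely many subanalytic families depending only on $X$ and $\Delta$. By Theorem \ref{CCL}, the set $\pi(\Sigma(H)\cap Z)$ lies on $O(H^\epsilon)$ hypersurfaces of bounded degree. None of their inverse images contains $Z$. By B\'ezout's theorem, $\Sigma(H)\cap Z$ therefore lies on $O(H^\epsilon)$ irreducible varieties of dimension $k-1$ and bounded degree. All these bounds depend only on $X$, $\Delta$ and $\epsilon$.

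Start with $Z=\mathbb A^m$ and repeat this at most $m$ times. We cover $\Sigma(H)$ by $O(H^{m\epsilon})$ good varieties. As $\epsilon$ is arbitrary, Lemma \ref{good} finishes the proof.
\end{proof}

\subsection{Proof of the main result II: characters of finite order}
In this subsection $\cG=\Gm^n$. Part (2) of Theorem \ref{ML} follows from part (1), applied over a larger field to the sets $\zeta_i^{-1}V$ given by the next proposition.

\begin{prop}\label{torsion}
Let $V$ be the zero locus of an ideal of $\Lambda$. There are finitely many torsion points $\zeta_1,\dots,\zeta_t$ with the following property: if $x\in\cG(\cO)$ and $x\zeta\in V$ for some torsion point $\zeta$, then $x\zeta_i\in V$ for some $i$.
\end{prop}

\begin{rem}
A result of this kind is proved in \cite{Se23} when $V$ contains no translate of a formal subgroup of positive dimension. As in \cite{Se18}, we use the Galois action on roots of unity. The rigidity argument which follows is related to the theorems of Chai \cite{Ch08}, Esnault--Kerz \cite{EK21} and Li \cite{Li26}, but we have to allow a factor on which the group acts trivially.
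\end{rem}

\begin{proof}
Let $\mathcal S$ be the set of pairs $(x,\zeta)$ with $x\in\cG(\cO)$, $\zeta$ torsion and $x\zeta\in V$. Let $\overline{\mathcal S}\subset\D\times\D$ be the zero locus of all functions in the coordinate ring of $\cG\times\cG$ which vanish on $\mathcal S$. Every $(x,\xi)\in\overline{\mathcal S}$ satisfies $x\xi\in V$. By Galois theory, $\mathcal S$ and hence $\overline{\mathcal S}$ are stable under $(x,\xi)\mapsto(x,\xi^\sigma)$ for $\sigma$ in an open subgroup of $\Z_p^\times$.

Keeping $\mathcal S$ fixed, enlarge $E$ so that each irreducible component of $\overline{\mathcal S}$ has a smooth rational point. The components then stay irreducible under further extensions of $E$, which we make freely. Let $W$ be a component which meets $\mathcal S$, and fix $(x_0,\zeta_0)\in W\cap\mathcal S$. Since there are finitely many components, it suffices to prove that
\begin{equation}\label{claim}
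(x,\xi)\in W\ \Longrightarrow\ (x,\zeta_0)\in W.
\end{equation}

Let $\kp$ and $F$ be the prime ideal and the field attached to $W$. From now on $\lambda$ and $D_v$ refer to the second factor. Apply Corollary \ref{independent} to $W\subset\D\times\D$, and intersect the resulting subspace with $0\times E^n$. We obtain a basis $c_1,\dots,c_n$ of $E^n$ and an integer $s$ such that, on $W$:
\begin{itemize}
\item the $\lambda_{c_j}$ with $j\leq s$ are bounded and algebraic over $F$;
\item the $\lambda_{c_j}$ with $j>s$ are algebraically independent over $F$.
\end{itemize}
Let $e_1,\dots,e_n$ be the dual basis, and let $L$ be the span of $e_{s+1},\dots,e_n$.

The component $W$ is stable under all $\sigma$ close to $1$. Differentiating at $\sigma=1$ gives, for each $f\in\kp$, the equation
\[\sum_j\lambda_{c_j}\,D_{e_j}f=0\quad\text{on }W.\]
By independence, $D_{e_j}f\in\kp$ for $j>s$. Let $G^\circ$ be the identity component of the smooth rigid group $\lambda^{-1}(L)\subset\D$. For $(x,\xi)\in W$ and $f\in\kp$, the function $h\mapsto f(x,\xi h)$ on $G^\circ$ has zero Taylor expansion at the identity, so it vanishes. Thus $W$ is stable under translation by $G^\circ$.

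Next we show that $\lambda(\xi)\in L$ for each $(x,\xi)\in W$, after enlarging $E$ so that this point is rational. Put $L'=L+E\lambda(\xi)$. Let $V'\subset\D$ be the zero locus of the prime ideal of all $g\in\Lambda_E$ such that $g\circ\exp$ vanishes on $L'$. Since $W$ is stable under $G^\circ$ and under all $\sigma$ close to $1$, this ideal contains $h\mapsto f(x,\xi h)$ for each $f\in\kp$. So $\{x\}\times\xi V'\subset W$, and $\lambda_{c_1},\dots,\lambda_{c_s}$ are bounded on $V'$. Lemma \ref{dimension} gives
\[\dim L'\leq\dim V'\leq n-s=\dim L.\]
Hence $L'=L$.

It follows that $(x,\xi)\mapsto\zeta_0\xi^{-1}$ maps the connected space $W$ into $\lambda^{-1}(L)$. The image contains the identity, so it lies in $G^\circ$. Since $W$ is stable under $G^\circ$, this proves \eqref{claim}.
\end{proof}

\subsection{A lower bound}
The following example quantifies the failure of finiteness observed in \cite{Se23}.

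\begin{exa}\label{example}
Let $q=1+p^2$, $t_j=q^j-1$ and $\pi_j(T)=\prod_{0\leq i<j}(T-t_i)$. The valuation of $\pi_j(t_j)$ is $e_j=2j+v_p(j!)\leq3j$. We construct
\[g=\sum_{j\geq0}c_j\pi_j\in\Z_p[[T]]\]
by choosing the $c_j\in\Z_p$ inductively. The value $g(t_j)$ depends only on $c_0,\dots,c_j$. As $c_j$ varies, the solution $b\in\Z_p$ of $q^b=1+p^2g(t_j)$ runs through a full residue class modulo $p^{e_j}$. So we can arrange that it is an integer $b_j$ with $0\leq b_j\leq(j^2+1)p^{3j}$, and that $(j,b_j)$ lies on no line through two of the earlier points.

Let $V\subset\Gm^2$ be given by $T_2=p^2g(T_1)$, and let $\gamma(a,b)$ be the point with coordinates $(q^a-1,q^b-1)$. The set $\Sigma=\gamma^{-1}(V)$ is a graph, so it contains no coset of rank $2$. A coset of smaller rank contains at most two of the points $(j,b_j)$. Hence $\gg\log H$ cosets contained in $\Sigma$ are needed to cover $\Sigma(H)$.
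\end{exa}

\section{Applications}\label{app}

\subsection{Weights of ordinary cohomology}

\begin{para}\label{hida}
Let $\mathsf F$ be a number field, and suppose that $E$ contains all its conjugates. Fix a neat compact open subgroup $K^p\subset\GL_d(\mathbb A_{\mathsf F}^{p,\infty})$ and a maximal compact subgroup $K_\infty$ at infinity. Let $K_p(c)\subset\GL_d(\cO_{\mathsf F}\otimes\Z_p)$ consist of the matrices which are unipotent upper triangular modulo $p^c$. For $c\geq2$ put
\[X_c=\GL_d(\mathsf F)\backslash\GL_d(\mathbb A_{\mathsf F})/K^pK_p(c)K_\infty\mathbb R_{>0}.\]
Let $\mathsf T$ be the group of diagonal matrices congruent to $1$ modulo $p^2$. Then $\mathsf T\cong\Z_p^n$ with $n=d[\mathsf F:\Q]$, and $\cO[[\mathsf T]]$ is the coordinate ring of $\Gm^n$. The weight lattice is $\Z^n$.

We use Hida's control theorem and independence of weight \cite{Hi98}, in their derived form (\cite[\S6]{KT17}; see also \cite[\S5.2]{ACC23}). They provide a bounded complex $P$ of finite free $\cO[[\mathsf T]]$-modules, depending on $\km$, and a homomorphism $\nu\mapsto\chi_\nu$ from $\Z^n$ to $\Gm^n(\cO)$, with the following property. For dominant $\nu$, the space $H^i(X_c,\mathcal V_\nu)^{\mathrm{ord}}_\km\otimes_E\overline\Q_p$ is dual to
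\[\bigoplus_\zeta H_i\big(P\otimes_{\cO[[\mathsf T]],\,\chi_\nu\zeta}\overline\Q_p\big).\]
Here $\zeta$ runs through the characters of $\mathsf T$ which factor through reduction modulo $p^c$.
\end{para}

\begin{proof}[Proof of Theorem \ref{coh}]
Let $V$ be the set of characters $\chi$ with $H_i(P\otimes_\chi\overline\Q_p)\neq0$. This condition says that the ranks at $\chi$ of the two differentials adjacent to $P_i$ add up to less than the rank of $P_i$. So $V$ is cut out by minors of the direct sum of these differentials. By \ref{hida}, a dominant $\nu$ has non-zero ordinary cohomology in degree $i$ at some level exactly when $\chi_\nu\zeta\in V$ for some torsion point $\zeta$. Now apply Theorem \ref{ML}(2).
\end{proof}

\begin{rem}
The same proof applies to any perfect complex over an Iwasawa algebra $\Lambda$, and to the locus where one of its homology groups has at least a given dimension. In particular, it applies to the jumps in rank of a perfect Selmer complex.
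\end{rem}

\subsection{Hodge--Tate--Sen weights}

\begin{para}
Let $K/\Q_p$ be a finite extension all of whose conjugates lie in $E$. Let $\mathcal R$ be a complete Noetherian local domain, flat over $\cO$ and with the same residue field. Assume that its rigid generic fibre $\mathcal X$ has a smooth $E$-rational point. This can be arranged by enlarging $E$ and passing to a component.

Consider a continuous upper triangular representation $G_K\to\GL_d(\mathcal R)$. Its Hodge--Tate--Sen weights $\kappa_{i,\tau}$, for $1\leq i\leq d$ and $\tau:K\hookrightarrow E$, are analytic functions on $\mathcal X$. Let $\mathcal K$ be their $E$-span.
\end{para}

\begin{thm}\label{sen}
There is a subspace $\mathcal K_0\subset\mathcal K$ whose elements are bounded on $\mathcal X$ and algebraic over $\Frac\mathcal R$, such that any elements of $\mathcal K$ which are linearly independent modulo $\mathcal K_0$ are algebraically independent over $\Frac\mathcal R$.
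\end{thm}

\begin{proof}
By class field theory, the diagonal entries give characters $\delta_i:\cO_K^\times\to\mathcal R^\times$. Let $\{g_l\}$ be a $\Z_p$-basis of $1+p^2\cO_K$. Up to a sign which depends on conventions,
\[\log\delta_i(g_l)=\sum_\tau\kappa_{i,\tau}\,\tau(\log g_l).\]
The matrix $(\tau(\log g_l))$ is invertible, so $\mathcal K$ is spanned by the functions $\log\delta_i(g_l)$.

Choose a surjection $\cO[[T_1,\dots,T_n]]\to\mathcal R$ such that the $\delta_i(g_l)$ are the images of $1+T_1,\dots,1+T_r$. This identifies $\mathcal X$ with a space $V$ as in \ref{setup}, for $\cG=\Gm^n$, and $\mathcal K$ with $\{\lambda_c|_V:c\in E^r\times0\}$. Let $N$ be given by Corollary \ref{independent}. Then $\mathcal K_0=\{\lambda_c|_V:c\in N\cap(E^r\times0)\}$ has the required properties.
\end{proof}

\end{document}
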